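\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Prescription of Hodge spectra]{Prescription of Hodge spectra by
link-like and graph-like thin manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed oriented manifold of dimension at least three we prescribe
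the volume and any finite part of the non-zero spectrum of the Hodge
Laplacian, with multiplicities and in all degrees at once. The only
restrictions are the symmetries imposed by Hodge theory. In particular, on
every closed oriented three-manifold the first eigenvalue of the curl
operator can have any multiplicity, and the first positive eigenvalue on
$1$-forms is unbounded among metrics of unit volume. In odd dimensions, the
spectrum in the middle degree can also be prescribed within any conformal
class. The proof combines a collapse along a link of spheres with a thickened
graph whose crossings are chosen at random.
\end{abstract}

\maketitle

%------------------------------------------------------------
\section{Introduction}

Thin manifolds carry spectral information from combinatorial objects into
Riemannian geometry. Colin de Verdi\`ere \cite{CdV86,CdV87} used thickened
graphs to show that in dimension $n\ge3$ any finite part of the spectrum of
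the Laplacian on functions can be prescribed, including multiplicities.
Lohkamp \cite{Lo} prescribed the volume as well. Exner and Post \cite{ExP}
determined the limit of the scalar spectrum for a general class of manifolds
shrinking to a graph, and pointed out that this limit does not depend on how
the graph is embedded.

Much less is known for differential forms. Graph-like manifolds do not help
directly: Egidi and Post \cite{EgP} showed that, under cohomological
assumptions on the cross-section, the eigenvalues which do not come from
functions diverge. Guerini \cite{Gu} prescribed finitely many \emph{simple}
eigenvalues on forms. Jammes did so within a conformal class away from the
middle degree \cite{J08}, constructed double eigenvalues \cite{J09}, and
prescribed multiplicities for $n\ge6$ in degrees below the middle one
\cite{J11}. This left open whether the eigenvalues on coexact forms of degree
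$\lfloor (n-1)/2\rfloor$ can have arbitrary multiplicity. In dimensions three
and four that is the only spectrum which does not come from functions. For
$n\ge4$ the middle degree was reached in \cite{J12}, but for the Witten
Laplacian, where a weight can be varied along with the metric. For $n=3$ the
multiplicities obtained there are bounded in terms of the topology.

A second question concerns the volume. Tanno \cite{Ta} asked whether the first
positive eigenvalue on $p$-forms is bounded among the metrics of unit volume
on a given manifold. It is unbounded for functions if $n\ge3$ \cite{CD}, and
for $2\le p\le n-2$ \cite{GP}. For $p=1$ one has to make the eigenvalues on
functions and on coexact $1$-forms large at the same time, and neither
construction does this. To our knowledge both questions have remained open, in
particular in dimension three.

The aim of this paper is to solve the prescription problem completely for
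oriented manifolds. We show that for every $n\ge3$ \emph{the volume and
finitely many non-zero eigenvalues in every degree can be chosen freely, with
multiplicities, subject only to the symmetries coming from $d$ and the Hodge
star}. If $n\equiv3 \pmod 4$, the signs of the eigenvalues of the curl
operator $*d$ can be chosen too. Both questions above are answered as special
cases.

The main observation is that for forms the role of the graph is played by a
\emph{link}. The inverse eigenvalues measure the size of the linking pairing
of exact forms, which does not depend on the metric, against the $L_2$-norm.
We collapse the metric along finitely many linked spheres, and the limit
operator is their weighted linking matrix. This matrix has no sign
restrictions, and the construction works equally well in the middle degree.

The collapse makes the volume small, so the volume and the scalar eigenvalues
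are supplied by a large thickened graph in $\Sph^3$. Here, in contrast to
\cite{ExP}, the embedding matters, because linked cycles of the graph may
produce low eigenvalues on $1$-forms. We choose the upper strand at each
crossing at random, which makes the linking numbers cancel to a sufficient
extent.

Several of the ideas we use are classical. The relation between helicity,
linking numbers and the first curl eigenvalue is due to Moffatt \cite{Mo} and
Arnold \cite{Ar}; see also \cite{FH}. The description of the spectrum by
$L_2$-norms alone goes back to Dodziuk \cite{Do}. Small eigenvalues caused by
the Euler class of a collapsing circle bundle were studied by Colbois and
Courtois \cite{CC}. The passage from approximate to exact multiplicities by a
fixed point argument is that of Colin de Verdi\`ere \cite{CdV87,CdV88}.

The paper is arranged as follows. Section~\ref{sec:prelim} introduces the
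linking pairing and an abstract comparison tool (Lemma~\ref{lem:main}).
Link-like manifolds are treated in Section~\ref{sec:link} and graph-like ones
in Section~\ref{sec:graph}. In Section~\ref{sec:main} we glue the two and
prove the main result, Theorem~\ref{thm:main}. Section~\ref{sec:appl} contains
its consequences and the conformal version, Theorem~\ref{thm:conf}.

%------------------------------------------------------------
\section{Preliminaries}
\label{sec:prelim}

\subsection{Laplacian on forms}
\label{ssec:forms}
Throughout, $M$ is a closed, connected, oriented manifold of dimension
$n\ge3$, and forms are real. The non-zero spectrum of the Laplacian on
$p$-forms is the union of its spectra on coexact $p$-forms and on coexact
$(p-1)$-forms. The operator $*d$ intertwines the Laplacians on coexact forms
of degrees $p$ and $n-1-p$. Hence all non-zero eigenvalues are determined by
those on coexact $p$-forms with $0\le p\le (n-1)/2$. If $n=2p+1$, then $*d$
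acts on coexact $p$-forms. It is symmetric for $n\equiv3\pmod4$. It is
skew-symmetric for $n\equiv1\pmod4$, and in that case all multiplicities in
this degree are even.

A \emph{rough metric} is a measurable Riemannian metric which is bounded above
and below by positive multiples of a smooth one. All rough metrics define the
same square integrable forms. For $1\le j\le n$ let $\E^j$ be the closed
subspace of $j$-forms $d\alpha$ with $\alpha,d\alpha\in L_2$, and write
\[
  j':=n+1-j .
\]
The \emph{linking pairing} is
\[
  L(\omega,\eta):=\int_M\alpha\wedge\eta,\qquad
  \omega=d\alpha\in\E^j,\quad \eta\in\E^{j'} .
\]
It depends neither on $\alpha$ nor on a metric, and Stokes' theorem gives
$L(\eta,\omega)=(-1)^{jj'}L(\omega,\eta)$. By Hodge theory and Rellich's
theorem $L$ is \emph{compact}, that is, continuous along pairs of weakly
convergent sequences.

Given a rough metric $g$, define $K_j\colon\E^j\to\E^{j'}$ by
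$\langle K_j\omega,\eta\rangle_g=L(\omega,\eta)$. Let $\alpha$ be the
primitive of $\omega$ of least norm. It is orthogonal to the closed forms, so
$*\alpha$ is exact by Poincar\'e duality, and
\[
  K_j\,d\alpha=*\alpha .
\]
Thus $\|K_j\|=\|K_{j'}\|$ is the least constant $\gamma$ such that every
$\omega\in\E^j$ has a primitive of norm at most $\gamma\|\omega\|$. For $j\le
j'$ we put
\[
  T_j:=K_j^*K_j\quad\text{if } j<j',\qquad T_j:=K_j\quad\text{if } j=j' .
\]
If $g$ is smooth, $T_j$ is orthogonally equivalent to the inverse of the
Laplacian (for $j<j'$) or of $*d$ (for $j=j'$) on coexact $(j-1)$-forms.

\subsection{Limits of norms}
We will use the following fact several times.

\begin{lem}
\label{lem:limit}
Let $\|\cdot\|_i$ be a sequence of norms on the spaces $\E^j$, bounded below
by a fixed $L_2$-norm. Let $\|\cdot\|_\infty$ be norms on closed subspaces
$\mathcal F^j\subset\E^j$, extended by $+\infty$. Suppose that
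\begin{enumerate}
\item[(a)] $\liminf\|\omega_i\|_i\ge\|\omega\|_\infty$ whenever
  $\omega_i\to\omega$ weakly,
\item[(b)] $\|\omega\|_i\to\|\omega\|_\infty$ for $\omega\in\mathcal F^j$.
\end{enumerate}
Then the norms of a compact bilinear form, or of a bounded linear functional,
converge to the norm of its restriction to the spaces $\mathcal F^j$.
\end{lem}

\begin{proof}
Take unit vectors which nearly attain the $i$-th norm. Along a subsequence
they converge weakly, and by (a) the limits lie in the unit balls of
$\|\cdot\|_\infty$. This bounds the upper limit. Testing with fixed vectors
and using (b) bounds the lower limit.
\end{proof}

The hypotheses hold with $\mathcal F^j=\E^j$ for uniformly equivalent rough
metrics which converge almost everywhere, since the square roots of the
coefficient matrices then converge strongly as multiplication operators. They
also hold if the weights of some pointwise components of a form tend to
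infinity while the remaining weights converge uniformly. In this case
$\mathcal F^j$ is defined by the vanishing of the former components. Our
metrics will depend continuously on a parameter in a compact set. Applying the
lemma along convergent sequences of parameters then gives uniform estimates.

\subsection{Comparison of eigenvalues}
\label{ssec:comp}
For each $j\le j'$ fix an integer $N_j\ge1$ and two $N_j\times N_j$ matrices:
a positive definite matrix $G_j^0$ and an orthogonal matrix $S_j$. We require
$S_j=I$ if $j<j'$, and $S_j^T=(-1)^jS_j$ if $j=j'$. Let $\B$ be a product of
closed balls of positive definite matrices, centred at the $G_j^0$. For
$G=(G_j)\in\B$ and $j<j'$ put $N_{j'}:=N_j$ and $G_{j'}:=I$.

A \emph{$\delta$-model} consists of rough metrics $g_G$ on $M$, depending
continuously in $L_\infty$ on $G\in\B$, and bounded linear maps
$\Phi_j\colon\E^j\to\R^{N_j}$, independent of $G$, such that
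\begin{align}
\label{eq:A}
  |L(\omega,\eta)-\langle S_j\Phi_j\omega,\Phi_{j'}\eta\rangle|
    &\le\delta\,\|\omega\|\,\|\eta\|
    &&(\omega\in\E^j,\ \eta\in\E^{j'},\ j\le j'),\\
\label{eq:B}
  \|\Phi_j\Phi_j^*-G_j\|&\le\delta &&(1\le j\le n).
\end{align}
Norms and adjoints refer to $g_G$.

\begin{lem}
\label{lem:main}
Let $V>0$. Suppose that for every $\delta>0$ there is a $\delta$-model with
$|\vol(M,g_G)-V|\le\delta$ on $\B$. Then for every $\eps>0$ there is a smooth
metric of volume $V$ for which each $T_j$ is orthogonally equivalent to
\[
  A_j^0\oplus T_j',\qquad A_j^0:=(G_j^0)^{1/2}S_j(G_j^0)^{1/2},\qquad
  \|T_j'\|\le\eps .
\]
\end{lem}

\begin{proof}
Mollify the metrics $g_G$ in charts, with a radius independent of $G$. The
matrix $\Phi_j\Phi_j^*$ is determined by the norms of the functionals
$\langle\xi,\Phi_j\,\cdot\,\rangle$. So by Lemma~\ref{lem:limit} a small
radius gives a $2\delta$-model of smooth metrics. After multiplying them by
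constants $1+O(\delta)$, we have an $O(\delta)$-model of smooth metrics of
volume $V$. Now \eqref{eq:A} says that
$K_j=\Phi_{j'}^*S_j\Phi_j+O(\delta)$. Together with \eqref{eq:B} this gives,
for $j<j'$ as well as for $j=j'$,
\begin{equation}
\label{eq:T}
  T_j=\Phi_j^*S_j\Phi_j+O(\delta).
\end{equation}

The map $B\mapsto B^TS_jB$ is a submersion from the invertible matrices to the
matrices with the same symmetry as $S_j$: its derivative sends
$\frac12(B^TS_j)^{-1}Y$ to $Y$. On a small closed ball $\mathcal A_j$ around
$A_j^0$ we can therefore write $A_j=B_j^TS_jB_j$, with $B_j$ continuous in
$A_j$ and equal to $(G_j^0)^{1/2}$ at the centre. Choose these balls,
independently of $\delta$, so small that $G(A):=(B_jB_j^T)_j$ lies in $\B$ and
all singular values of $A_j$ exceed some $2\sigma>0$.

For $A\in\prod_j\mathcal A_j$ we use the metric $g_{G(A)}$. By \eqref{eq:B},
the map $\Phi_j^*(B_j^T)^{-1}$ differs by $O(\delta)$ from the isometry $J_j$
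in its polar decomposition. Then \eqref{eq:T} becomes
\[
  T_j=J_jA_jJ_j^*+O(\delta).
\]
Let $P_j$ be the spectral projection of $T_j^*T_j$ for $[\sigma^2,\infty)$. It
commutes with $T_j$. For small $\delta$ it has rank $N_j$, depends
continuously on $A$, and satisfies $P_j=J_jJ_j^*+O(\delta)$ and
$T_j(1-P_j)=O(\delta)$. Let $\tilde J_j$ be the isometry in the polar
decomposition of $P_jJ_j$. The matrix
\[
  F_j(A):=\tilde J_j^*T_j\tilde J_j=A_j+O(\delta)
\]
represents $T_j$ on the range of $P_j$, has the same symmetry as $A_j$, and is
continuous in $A$. For small $\delta$ the map $A\mapsto A^0+A-F(A)$ sends
$\prod_j\mathcal A_j$ into itself. By Brouwer's theorem it has a fixed point,
and there $F(A)=A^0$.
\end{proof}

\begin{rem}
\label{rem:conf}
The proof applies equally to the single degree $j=j'$, and the volume may be
dropped from both hypothesis and conclusion. If the $g_G$ are conformal to a
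smooth metric $g_0$, we mollify only the conformal factor, and the resulting
metric is conformal to $g_0$.
\end{rem}

%------------------------------------------------------------
\section{Link-like manifolds}
\label{sec:link}

In this section we obtain \eqref{eq:A} and \eqref{eq:B} in the degrees $2\le
j\le n-1$. The data $N_j$, $G_j^0$, $S_j$ are arbitrary.

\subsection{Definition of the link}
We first write the matrices $G_j$ as sums of matrices of rank one. Each term
will correspond to a component of the link.

\begin{lem}
\label{lem:weights}
If $\B$ is small enough, then for $2\le j\le n-1$ there are a finite set
$I_j$, vectors $v_a\in2\Z^{N_j}$ and continuous functions $w_a>0$ on $\B$
\textup($a\in I_j$\textup) such that
\[
  G_j=\sum_{a\in I_j}w_a(G)\,v_av_a^T .
\]
\end{lem}

\begin{proof}
The convex cone generated by the matrices $vv^T$, $v\in2\Z^{N_j}$, is dense in
the positive semidefinite cone and so contains its interior. Choose a basis of
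the symmetric matrices consisting of such $vv^T$. Subtract a small positive
multiple of their sum from the central value of $G_j$, and write the remainder
as a positive combination of further $vv^T$. Varying the coefficients of the
basis covers a neighbourhood.
\end{proof}

We regard the sets $I_j$ as disjoint. A \emph{tube of codimension $j$} is the
image $U$ of $\Sph^{n-j}\times D$, where $D=[-\frac12,\frac12]^j$, under an
embedding of $\Sph^{n-j}\times\R^j$ into a fixed coordinate ball of $M$. Write
$y$ for the coordinates on $D$. The \emph{Thom form} $\tau$ of the tube equals
$dy=dy_1\wedge\dots\wedge dy_j$ on $U$ and $0$ elsewhere. It is closed as a
distribution, being the pull-back of a form of top degree on $\R^j$. It is
supported in a ball and $j\le n-1$, so it is exact.

If $f\in L_2(D)$ has mean zero, the Neumann problem on $D$ provides a
$(j-1)$-form $\xi\in L_2(\R^j)$, supported in $D$, with $d\xi=f\,dy$. The
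pull-back of $\xi$ is supported in $U$, and its product with any multiple of
$dy$ vanishes because $j-1\ge1$. Consequently:
\begin{equation}
\label{eq:means}
\begin{minipage}{0.8\textwidth}
the pairing $L$ of two forms $f(y)\,dy$, carried by disjoint tubes or by the
same tube, depends only on the means of the two densities.
\end{minipage}
\end{equation}
Taking smooth densities with small disjoint supports, we see that $L$ of two
Thom forms is the linking number of the corresponding spheres, up to a sign
fixed by conventions \cite{BT}. For a single tube with $j=j'$ it is the
linking number of two parallel spheres.

\begin{lem}
\label{lem:link}
There are disjoint tubes $U_a$ of codimension $j$, for $a\in I_j$ and $2\le
j\le n-1$, whose Thom forms satisfy
\[
  L(\tau_a,\tau_b)=\langle S_jv_a,v_b\rangle
  \qquad(a\in I_j,\ b\in I_{j'},\ j\le j').
\]
Here we assume that $S_j$ has integer entries, as it will below.
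\end{lem}

\begin{proof}
For $j=j'$ both sides have the same symmetry in $a$ and $b$, so it suffices to
consider unordered pairs. For each pair $a\ne b$ in the statement take
$|\langle S_jv_a,v_b\rangle|$ Hopf links of round spheres of dimensions $n-j$
and $n-j'$. Orient them to give the required sign, and label their components
$a$ and $b$. Add one more round sphere for each label, and place all these
objects in disjoint small balls.

Now join the spheres with the same label by oriented connected sums along
arcs. Since $n\ge3$ and all codimensions are at least $2$, the arcs can be
chosen to avoid each other and, except at their ends, all the spheres. We
obtain one embedded sphere for each label. Its normal bundle is trivial, as
for any connected sum of framed spheres. It is homologous to the union of its
summands in the complement of the other spheres, so the linking numbers add up
to the required values.

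It remains to treat $a=b$, where $j=j'$. If $j$ is odd, both sides vanish by
skew-symmetry. Let $j$ be even. Changing the framing by a map
$\chi\colon\Sph^{j-1}\to SO(j)$ changes the linking number of two parallel
spheres by plus or minus the degree of $\theta\mapsto\chi(\theta)e_1$. For the
product of the reflections in $\theta^\perp$ and $e_1^\perp$ this degree is
$\pm2$ \cite[\S23]{St}, and powers of this map give every even integer. The
standard framings of the round spheres have self-linking number $0$. Spheres
with the same label are unlinked, so their framed connected sum also has
self-linking number $0$. Since $\langle S_jv_a,v_a\rangle$ is even, it can be
attained.
\end{proof}

Give $\Sph^{n-j}$ the round metric $h$ of volume $1$. For $a\in I_j$ and
$\omega\in\E^j$ let $\phi_a(\omega)$ be the mean over $\Sph^{n-j}\times D$ of
the coefficient of $dy$ in $\omega|_{U_a}$. Put
\[
  \Psi_j\omega:=\sum_{a\in I_j}\phi_a(\omega)\,v_a,\qquad
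  b_j(\omega,\eta):=L(\omega,\eta)-\langle S_j\Psi_j\omega,\Psi_{j'}\eta\rangle
  \quad(j\le j').
\]
The bilinear form $b_j$ is compact. We call $\omega\in\E^j$ a \emph{flux form}
if it is a multiple $f\,dy$ of $dy$ on each $U_a$, $a\in I_j$, and vanishes
elsewhere.

\begin{lem}
\label{lem:flux}
The form $b_j$ vanishes on pairs of flux forms.
\end{lem}

\begin{proof}
A flux form is closed and the spheres are connected, so $f$ depends on $y$
only. By \eqref{eq:means} we may replace $f\,dy$ by $\phi_a(\omega)\tau_a$.
Now apply Lemma~\ref{lem:link}.
\end{proof}

\subsection{Definition of the thickened link}
Fix a smooth metric $g_0$ on $M$. For $t\ge1$ and $G\in\B$ put
$g_t:=t^{-2}\hat g_t$, where $\hat g_t:=g_0$ outside the tubes and
\[
  \hat g_t:=t^{-2/n}\,w_a(G)^{-2/(n-j)}\,h+t^{2/n}\,|dy|^2
  \qquad\text{on } U_a,\ a\in I_j .
\]
Consider, in a tube of codimension $l$, a component of a form with $q$ factors
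along the sphere and $r$ factors along the cube. Up to constants, its weight
in $t\|\cdot\|^2_{\hat g_t}$ is
\begin{equation}
\label{eq:weight}
  t\cdot t^{(2l-n)/n}\cdot t^{2(q-r)/n}=t^{2(q+l-r)/n}.
\end{equation}
This equals $1$ for the component $dy$ and is at least $t^{2/n}$ for all
others. Outside the tubes the weight is $t$.

\subsection{Convergence to the linking matrix}
Put $\Phi_j:=t^{(j-j')/2}\Psi_j$.

\begin{thm}
\label{thm:link}
For the metrics $g_t$ and $2\le j\le n-1$ we have $\Phi_j\Phi_j^*=G_j$, and
\eqref{eq:A} holds with $\delta\to0$ as $t\to\infty$, uniformly on $\B$. The
first assertion depends only on the metric in the tubes.
\end{thm}

\begin{proof}
Passing from $\hat g_t$ to $g_t$ multiplies the squared norm of a $j$-form by
$t^{2j-n}$. Hence $\|\tau_a\|^2_{g_t}=t^{j-j'}/w_a$. The functional $\phi_a$
is represented by $\tau_a/\|\tau_a\|^2\in\E^j$, and the $\tau_a$ are mutually
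orthogonal. Therefore $\Phi_j\Phi_j^*=\sum_aw_av_av_a^T=G_j$.

The left-hand side of \eqref{eq:A} is $|b_j(\omega,\eta)|$, and
\[
  \|\omega\|_{g_t}\|\eta\|_{g_t}
  =\bigl(t^{1/2}\|\omega\|_{\hat g_t}\bigr)
   \bigl(t^{1/2}\|\eta\|_{\hat g_t}\bigr).
\]
By \eqref{eq:weight}, Lemma~\ref{lem:limit} applies to the norms
$t^{1/2}\|\cdot\|_{\hat g_t}$, with $\mathcal F^j$ the space of flux forms. By
Lemma~\ref{lem:flux} the norm of $b_j$ tends to $0$.
\end{proof}

%------------------------------------------------------------
\section{Graph-like manifolds of given volume}
\label{sec:graph}

The volume of $g_t$ tends to $0$. We now construct a sphere which carries the
volume and the scalar eigenvalues, and has no other low eigenvalues.

Fix $N\ge1$, $V_0>0$ and a compact set $\mathcal C$ of families
$c=(c_{ii'})_{0\le i<i'\le N}$ of positive numbers. For $a\in\R^{N+1}$ put
\[
  q_c(a):=\sum_{i<i'}c_{ii'}(a_i-a_{i'})^2 .
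\]
Given disjoint subsets $W_0,\dots,W_N$ of a manifold, let $W_*$ denote the
complement of their union. For a function $u$ let $a_i(u)$ be its mean over
$W_i$, and let $\bar a(u)$ be the average of these $N+1$ numbers. We write
$u^\flat$ for the function equal to $a_i(u)$ on $W_i$ and to $\bar a(u)$ on
$W_*$.

\begin{thm}
\label{thm:graph}
For $n\ge3$ and $\delta>0$ there are disjoint measurable sets
$W_0,\dots,W_N\subset\Sph^n$ and rough metrics $h_c$, continuous in
$c\in\mathcal C$, such that
\begin{gather}
\label{eq:F1}
  \vol W_i=V_0,\qquad \vol W_*\le\delta,\\
\label{eq:F2}
  \|u-u^\flat\|\le\delta\,\|du\|\qquad(u\in H^1),\\
\label{eq:F3}
  (1-\delta)\,q_c(a)\le\min\{\,\|du\|^2 : a(u)=a\,\}\le(1+\delta)\,q_c(a),\\
\label{eq:F4}
  \|K_j\|\le\delta\qquad(2\le j\le n-1).
\end{gather}
The metric is independent of $c$ on the $W_i$. It is smooth and independent of
$c$ on some non-empty open set $O\subset W_*$.
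\end{thm}

We first treat $n=3$. In Sections~\ref{ssec:def}--\ref{ssec:two}, constants
and the symbols $O$ and $o$ are uniform in $c$ and refer to an integer
$m\to\infty$.

\subsection{Definition of the thickened graph}
\label{ssec:def}
Take the complete graph on $\nu=(N+1)m$ vertices, divided into $N+1$ clusters
of size $m$. Draw it in the plane with straight edges and vertices in general
position. Replace the vertices by small discs and the edges by much thinner
bands. This gives a compact surface $F$ with corners and an immersion
$\pi\colon F\to\R^2$. The double points of $\pi$ form disjoint parallelograms,
one for each pair of crossing edges.

At each crossing declare one of the two bands to be the upper one. This choice
will be made in Section~\ref{ssec:two}. Let $H$ be a smooth function on $F$
which equals $2$ on the upper and $0$ on the lower parallelograms. Then
\[
  F\times[0,1]\to\R^3\subset\Sph^3,\qquad (x,z)\mapsto(\pi(x),H(x)+z)
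\]
is an embedding. Its image $\Omega$ is the closure of a Lipschitz domain, and
consists of vertex pieces $P_k$ and edge pieces $Q_e$.

Identify each vertex disc with the Euclidean disc of area $1$, in such a way
that the bands are attached along disjoint arcs of length $1/\nu$. Identify
each band with $[0,1]^2$, so that its ends are glued to these arcs with
constant speed. Each piece of $\Omega$ now has a Euclidean product metric, and
we scale its lengths by
\[
  R:=(V_0/m)^{1/3}\ \text{ on } P_k,\qquad
  \kappa_e:=\begin{cases}
     m^{-7/4}&\text{on $Q_e$, if $e$ lies within a cluster,}\\
     c_{ii'}m^{-2}&\text{on $Q_e$, if $e$ joins clusters $i$ and $i'$.}
  \end{cases}
\]
The metric jumps across the interfaces, which is allowed. For large $m$ we
have $\kappa_e\le m^{-7/4}\le R$. Let $W_i$ be the union of the vertex pieces
of the $i$-th cluster. Then $\vol W_i=V_0$, and the total volume of the edge
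pieces is $o(1)$.

\subsection{Estimates for functions}

\begin{lem}
\label{lem:fun}
On $\Omega$, the estimates \eqref{eq:F2} and \eqref{eq:F3} hold with
$\delta=o(1)$.
\end{lem}

\begin{proof}
The function which equals $a_i$ on $W_i$ and is affine along the edges has
energy $q_c(a)$. This gives the upper bound in \eqref{eq:F3}.

Now let $\|du\|_\Omega=1$ and $a=a(u)$. Let $u_k$ be the mean of $u$ over
$P_k$, and $u_{ke}$ its mean over the interface of $P_k$ and $Q_e$. The trace
and Poincar\'e inequalities on the unscaled vertex piece give
\begin{equation}
\label{eq:trace}
  \sum_k\sum_{e\ni k}|u_{ke}-u_k|^2\le C\nu R^{-1}=O(m^{4/3}).
\end{equation}
The energy on $Q_e$, for $e=kk'$, is at least $\kappa_e|u_{ke}-u_{k'e}|^2$.
Since $m^{4/3}m^{-7/4}\to0$, the triangle inequality yields
$\sum_e\kappa_e|u_k-u_{k'}|^2\le1+o(1)$. We apply Jensen's inequality to the
edges between clusters, and sum the edges within each cluster exactly. With
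$i(k)$ denoting the cluster of $k$, this gives
\begin{equation}
\label{eq:discrete}
  q_c(a)+m^{-3/4}\sum_k|u_k-a_{i(k)}|^2\le1+o(1).
\end{equation}
The lower bound in \eqref{eq:F3} follows. Moreover,
\[
  \sum_k\|u-a_{i(k)}\|_{P_k}^2\le CR^2+R^3\sum_k|u_k-a_{i(k)}|^2=O(m^{-1/4}).
\]
Finally, \eqref{eq:trace} and \eqref{eq:discrete} show that $|u_{ke}-\bar
a|^2=O(m^{4/3})$. Choosing one endpoint $k$ of each edge $e$, we obtain
\[
  \sum_e\|u-\bar a\|^2_{Q_e}
  \le C\sum_e\bigl(\kappa_e^3|u_{ke}-\bar a|^2+\kappa_e^2\|du\|_{Q_e}^2\bigr)
  =o(1).
\]
This proves \eqref{eq:F2}.
\end{proof}

\subsection{Estimates for two-forms}
\label{ssec:two}
This is the only step in which the embedding matters.

\begin{lem}
\label{lem:hel}
The upper bands can be chosen, independently of $c$, in such a way that
\[
  |L(\omega,\omega)|\le O(m^{-1/4})\,\|\omega\|_\Omega^2
\]
for all $\omega\in\E^2(\Sph^3)$ which vanish outside $\Omega$.
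\end{lem}

\begin{proof}
Such forms correspond to divergence-free $L_2$ vector fields on $\Omega$ with
zero normal component. On a bounded Lipschitz domain, the smooth
divergence-free fields with compact support in the interior are dense among
these \cite[Ch.~I, Thm.~1.4]{Te}. We may therefore assume that $\omega$ is
smooth and supported in the interior.

On $F\times[0,1]$ write $\omega=\omega_F(z)+dz\wedge\beta(z)$, where
$\omega_F(z)$ and $\beta(z)$ are forms on $F$, and put
$\bar\beta:=\int_0^1\beta\,dz$. Since $d_F\beta=\partial_z\omega_F$, the form
$\bar\beta$ is closed. It also vanishes near $\partial F$. On the band of $e$
we can thus write $\bar\beta=d\psi_e$, where $\psi_e$ equals $0$ on one long
side and a constant $\phi_e$ on the other. Up to sign, $\phi_e$ is the flux of
$\omega$ through every cross-section of $Q_e$. By Cauchy--Schwarz,
\begin{equation}
\label{eq:fluxbound}
  \phi_e^2\le\kappa_e\|\omega\|^2_{Q_e}.
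\end{equation}

As $\omega$ has compact support in $\R^3$, any primitive on $\R^3$ can be used
to compute $L(\omega,\omega)$. We take the one obtained by integrating along
vertical lines from $-\infty$. On $\Omega$ it equals
\[
  \alpha_0:=\int_0^z\beta(z')\,dz' ,
\]
except over the upper parallelograms, where the form $\bar\beta$ of the lower
band has to be added. The vertical segments of $\Omega$ have length at most
$R$, so $\|\alpha_0\|\le R\|\omega\|$.

If $e$ passes below $f$, the additional term contributes $\pm\int
d\psi_e\wedge d\psi_f$, integrated over the parallelogram. The function
$\psi_e$ is constant on each of two opposite sides, and $\psi_f$ is constant
on each of the other two. By Stokes' theorem the contribution is
$\pm\phi_e\phi_f$, with a sign independent of $\omega$. Exchanging the upper
and the lower band reverses the order of the factors, and hence the sign.
Therefore
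\[
  L(\omega,\omega)=\int_\Omega\alpha_0\wedge\omega
    +\frac12\sum_{e,f}\Gamma_{ef}\,\phi_e\phi_f .
\]
Here $\Gamma$ is symmetric, $\Gamma_{ef}=0$ unless $e$ and $f$ cross, and for
each crossing we are free to choose $\Gamma_{ef}=\pm1$.

Choose these signs independently with equal probabilities. A product
$\Gamma_{e_1e_2}\Gamma_{e_2e_3}\Gamma_{e_3e_4}\Gamma_{e_4e_1}$ has mean zero
unless $e_1=e_3$ or $e_2=e_4$. There are fewer than $\nu^2/2$ edges, so the
mean of $\tr\Gamma^4$ is at most $\nu^6$. Hence $\|\Gamma\|\le\nu^{3/2}$ for
some choice of signs. For this choice, \eqref{eq:fluxbound} gives
\[
  |L(\omega,\omega)|\le\bigl(R+\nu^{3/2}m^{-7/4}\bigr)\|\omega\|_\Omega^2 .
  \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph} for $n=3$]
Fix a large $m$. Give $O:=\Sph^3\setminus\Omega$ the metric $s^2g_0$, where
$g_0$ is round, and let $s\to0$. On $O$ the squared norms of functions,
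$1$-forms and $2$-forms carry the factors $s^3$, $s$ and $s^{-1}$. In
particular \eqref{eq:F1} holds. The Poincar\'e inequality for $g_0$ gives
\[
  \|u-\bar a(u)\|_O^2\le C_m s^3\|du\|^2_{g_0}\le C_m's^2\|du\|^2_{h_c},
\]
so \eqref{eq:F2} follows from Lemma~\ref{lem:fun}. The lower bound in
\eqref{eq:F3} is inherited from $\Omega$. For the upper bound, extend the test
functions of Lemma~\ref{lem:fun} by a fixed extension operator preserving
constants. This costs energy $O(s)\,q_c(a)$. Finally, Lemma~\ref{lem:limit}
applies to $\E^2$, with $\mathcal F^2$ the forms vanishing on $O$. Since $L$
is symmetric on $\E^2$, Lemma~\ref{lem:hel} gives \eqref{eq:F4}.
\end{proof}

\subsection{Higher dimensions}
We pass from $n-1$ to $n$ by a short suspension.

\begin{proof}[Proof of Theorem~\ref{thm:graph} for $n\ge4$]
Put $f(r):=1-|r|$ and $m_k:=\int_{-1}^1f^k\,dr$, and let $\rho>0$ be small.
Apply the theorem in dimension $n-1$ with $\delta$, $V_0$ and $c$ replaced by
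$\rho$, $V_0/(\rho m_{n-1})$ and $c/(\rho m_{n-3})$. Call the result $(Y,h^Y)$,
with subsets $W_i^Y$ and $O^Y$. Identify $\Sph^n$ without its poles with
$(-1,1)\times Y$, and put
\[
  h_c:=\rho^2dr^2+f(r)^2h^Y,\qquad W_i:=(-1,1)\times W_i^Y,\qquad
  O:=(0,1)\times O^Y .
\]
This is a rough metric on $\Sph^n$, and \eqref{eq:F1} holds with
$\delta=\rho$. We show the remaining estimates with $\delta=C\rho$, where
constants $C$ depend only on $n$, $N$, $V_0$ and $\mathcal C$.

For a smooth function $u$,
\[
  \|du\|^2=\int_{-1}^1\bigl(\rho^{-1}f^{n-1}\|\partial_ru\|_Y^2
     +\rho f^{n-3}\|d_Yu\|_Y^2\bigr)\,dr .
\]
Let $A(r)\in\R^{N+1}$ be the vector of means of $u(r,\cdot)$ over the sets
$W_i^Y$. Then $a(u)$ is the mean of $A$ with weight $f^{n-1}$. Hardy's
inequality
\[
  \int_{-1}^1|A(r)-A(0)|^2f^{n-3}\,dr\le C\int_{-1}^1|A'|^2f^{n-1}\,dr,
\]
together with $f^{n-1}\le f^{n-3}$ and Cauchy--Schwarz on $W_i^Y$, gives
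\begin{equation}
\label{eq:hardy}
  \int_{-1}^1|A(r)-a(u)|^2f^{n-3}\,dr\le C\rho^2\|du\|^2 .
\end{equation}
Since $\rho\vol Y\le C$, estimate \eqref{eq:F2} follows from \eqref{eq:hardy}
and from \eqref{eq:F2} on each slice. The lower bound in \eqref{eq:F3} on each
slice gives
\[
  \|du\|^2\ge\frac{1-\rho}{m_{n-3}}\int_{-1}^1q_c(A(r))\,f^{n-3}\,dr .
\]
By \eqref{eq:hardy} this implies $q_c(a(u))^{1/2}\le(1+C\rho)\|du\|$. For the
upper bound in \eqref{eq:F3} we use functions independent of $r$, which lie in
$H^1(\Sph^n)$ because $n\ge3$.

As $\|K_j\|=\|K_{j'}\|$, it suffices to prove \eqref{eq:F4} for $2\le j\le
j'$. In this range $j\le n-2$. Let $\omega=\omega_T(r)+dr\wedge\omega_N(r)$ be
a smooth exact $j$-form. Then
\[
  \|\omega\|^2=\int_{-1}^1\bigl(\rho f^{n-1-2j}\|\omega_T\|_Y^2
     +\rho^{-1}f^{j'-j}\|\omega_N\|_Y^2\bigr)\,dr .
\]
Choose $|r_0|\le\frac12$ with $\rho\|\omega_T(r_0)\|_Y^2\le C\|\omega\|^2$. By
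\eqref{eq:F4} on $Y$, we have $\omega_T(r_0)=d\beta$ with
$\|\beta\|_Y\le\rho\|\omega_T(r_0)\|_Y$. The form
$\alpha(r):=\beta+\int_{r_0}^r\omega_N$ is a primitive of $\omega$ away from
the poles. Since $j'-j\ge0$ and $f(r)\le2f(r')$ for $r'$ between $r_0$ and
$r$, Cauchy--Schwarz gives
\[
  \|\alpha\|^2=\int_{-1}^1\rho f^{j'-j}\|\alpha(r)\|_Y^2\,dr
  \le C\rho^2\|\omega\|^2 .
\]
Cut-off functions around the poles can have arbitrarily small Dirichlet
integral. Hence $d\alpha=\omega$ on all of $\Sph^n$, and \eqref{eq:F4}
follows.
\end{proof}

%------------------------------------------------------------
\section{Prescription of the spectra}
\label{sec:main}

We can now state the main result. By Section~\ref{ssec:forms}, its hypotheses
allow every finite initial part of the spectrum which is compatible with Hodge
theory.

\begin{thm}
\label{thm:main}
Let $M$ be a closed, connected, oriented manifold of dimension $n\ge3$, and
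let $V,\Lambda>0$. For each integer $0\le p\le(n-1)/2$ let a finite, possibly
empty list
\[
  0<\lambda_{p,1}\le\lambda_{p,2}\le\dots\le\Lambda
\]
be given. If $n\equiv1\pmod4$, suppose that every value occurs an even number
of times in the list for $p=(n-1)/2$. Then $M$ has a smooth metric of volume
$V$ such that, for every $p$, the eigenvalues $\le\Lambda$ of the Laplacian on
coexact $p$-forms, counted with multiplicity, are exactly the $\lambda_{p,i}$.

If $n\equiv3\pmod4$ and $p=(n-1)/2$, one can moreover require the
corresponding eigenvalues of $*d$ to be $\mu_i=\pm\lambda_{p,i}^{1/2}$, with
any given choice of signs.
\end{thm}

\subsection{Definition of the limit matrices}
\label{ssec:data}
By appending two equal entries larger than $\Lambda$, we may assume that no
list is empty. For $j=p+1$ let $N_j$ be the length of the $p$-th list. For
$j\ge2$ we choose the data of Section~\ref{ssec:comp} as follows.
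\begin{itemize}
\item If $j<j'$, let $G_j^0=\diag(\lambda_{p,i}^{-1})$.
\item If $j=j'$ is even, let $G_j^0=\diag(\lambda_{p,i}^{-1/2})$ and
  $S_j=\diag(\sgn\mu_i)$.
\item If $j=j'$ is odd, let $G_j^0=\diag(\lambda_{p,i}^{-1/2})$, and let $S_j$
  have one block $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$
  for each pair of equal entries.
\end{itemize}

For $j=1$ put $N:=N_1$ and $V_0:=V/(N+1)$. Identify $\R^N$ isometrically with
the vectors of sum zero in $\R^{N+1}$, and let $\Delta_c$ be the operator of
$q_c$ on this space. The map $c\mapsto\Delta_c$, with real $c_{ii'}$ allowed,
is a linear isomorphism onto the symmetric operators.

As in \cite{CdV87}, any spectrum is attained with positive $c$. Indeed, let
$\Pi_i$ be the orthogonal projection onto the vectors of sum zero supported in
the last $N+2-i$ coordinates, and put $\lambda_{0,0}:=0$. These projections
are nested, so
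\[
  \Delta_{c^0}:=V_0\sum_{i=1}^N(\lambda_{0,i}-\lambda_{0,i-1})\,\Pi_i
\]
has the eigenvalues $V_0\lambda_{0,i}$. The off-diagonal entries of each
$\Pi_i$ are non-positive and those of $\Pi_1$ are negative, so $c^0>0$. Put
$G_1^0:=V_0\Delta_{c^0}^{-1}$. If $\B$ is small, the relation
\begin{equation}
\label{eq:c}
  G_1=V_0\Delta_c^{-1}
\end{equation}
defines $c$ as a continuous function of $G\in\B$, with values in a compact set
$\mathcal C$ of positive families. We fix such a $\B$, small enough for
Lemma~\ref{lem:weights}, and the link of Lemma~\ref{lem:link}.

With these data, the conclusion of Lemma~\ref{lem:main} for
$\eps<\min(\Lambda^{-1},\Lambda^{-1/2})$ gives Theorem~\ref{thm:main}. It
remains to construct the models.

\subsection{Definition of the glued manifold}
Fix a small $\delta>0$ and let $Z=(\Sph^n,h_c)$ be as in
Theorem~\ref{thm:graph}, with $c$ given by \eqref{eq:c}. Choose normal
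coordinates $x$ at a point of $O$. Let $M'$ be $M$ without an open ball whose
closure does not meet the tubes. For large $t$, remove $B_t:=\{|x|<1/t\}$ from
$Z$ and glue in $(M',g_t)$. The result $X_t$ is diffeomorphic to $M$ and
carries rough metrics which depend continuously on $G$.

Let $E_t:=\{1/t<|x|<2/t\}\subset Z$. By means of $x\mapsto tx$ we identify
$M'\cup E_t$ with a fixed neighbourhood of $M'$ in $M$. On it, the metric of
$X_t$ is uniformly equivalent to $g_t$. In what follows $C$ depends only on
$n$. The symbols $O$ and $o$ refer to $t\to\infty$ with $\delta$ fixed, and
are uniform in $G$.

\subsection{Estimates in the intermediate degrees}
Let $2\le j\le n-1$ and define $\Phi_j$ as in Theorem~\ref{thm:link}. Then
$\Phi_j\Phi_j^*=G_j$ on $X_t$ as well.

\begin{lem}
\label{lem:glue.forms}
On $X_t$, estimate \eqref{eq:A} holds for $2\le j\le j'$ with the constant
$C\delta+o(1)$.
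\end{lem}

\begin{proof}
Let $\omega\in\E^j$ and $\eta\in\E^{j'}$ have norm $1$. On a Euclidean shell
$d$ has closed range. By scaling, $\omega=d\alpha$ on $E_t$ with
$\|\alpha\|\le C/t$. Take a cut-off function $\chi$ with compact support in
$E_t$, equal to $1$ for $5/4\le t|x|\le7/4$, and with $|d\chi|\le Ct$. The
form $\omega-d(\chi\alpha)$ has norm at most $C$ and vanishes on the middle
part of the shell. It therefore splits into closed forms $\omega^M$ and
$\omega^Z$, supported on the two sides. Split $\eta$ in the same way. The
subtracted terms have primitives of norm $O(1/t)$, so
\[
  L(\omega,\eta)=L(\omega^M+\omega^Z,\eta^M+\eta^Z)+O(1/t).
\]

The forms $\omega^Z$ and $\eta^Z$ have degree at most $n-1$ and compact
support in the open ball $Z':=Z\setminus\{t|x|\le3/2\}$. So they have
primitives with compact support in $Z'$. It follows that the mixed terms
vanish and that $L(\omega^Z,\eta^Z)$ can be computed on $Z$. By \eqref{eq:F4}
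its modulus is at most $C\delta$.

The form $\omega^M$ is exact on $X_t$. Any primitive of it is closed on $Z'$
and has positive degree, so it is exact there. After subtracting an exact
form, we may assume that the primitive has compact support in $M'\cup E_t$.
The same holds for $\eta^M$. Hence both forms, extended by zero, are exact on
$M$, and $L(\omega^M,\eta^M)$ can be computed on $M$. On the tubes they agree
with $\omega$ and $\eta$. Theorem~\ref{thm:link} now gives
$L(\omega^M,\eta^M)=\langle S_j\Phi_j\omega,\Phi_{j'}\eta\rangle+o(1)$.
\end{proof}

\subsection{Estimates for functions}
The sets $W_i$ are subsets of $X_t$, and $W_*$ now contains $M'$.

\begin{lem}
\label{lem:glue.fun}
On $X_t$, the estimates \eqref{eq:F1}--\eqref{eq:F3} hold with
$C\delta+o(1)$ in place of $\delta$.
\end{lem}

\begin{proof}
All tubes have codimension $2\le l\le n-1$. By \eqref{eq:weight}, up to
constants the volume density of $\hat g_t$ is at most $t^{1-2/n}$ and its
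weights on $1$-forms are at least $t^{-1+2/n}$. In particular
$\vol(M',g_t)=O(t^{1-n})$, which gives \eqref{eq:F1}.

Let $u\in H^1(X_t)$ with $\|du\|=1$. Extending $u$ from $E_t$ into $B_t$, we
obtain $\tilde u\in H^1(Z)$ with $\|d\tilde u\|\le C$. Thus
$\|u-u^\flat\|\le C\delta$ on $Z\setminus B_t$. Let $u_E$ be the mean of $u$
over $E_t$. The Poincar\'e inequality for $g_0$ on $M'\cup E_t$ and the above
bounds on the weights give $\|u-u_E\|^2_{M'}=O(t^{-4/n})$. The Sobolev
inequality on $Z$ and H\"older's inequality give $|u_E-\bar
a(u)|^2=O(t^{n-2})$. Hence
\[
  \|u-\bar a(u)\|^2_{M'}=O(t^{-4/n})+O(t^{-1}),
\]
and \eqref{eq:F2} follows.

For \eqref{eq:F3}, let $u_0$ be the minimizer on $Z$ with means $a$. It is
harmonic in $O$, so $|du_0|=O(1)\|du_0\|$ pointwise near $x=0$. We can make it
constant on $B_t$ at an energy cost $O(t^{-n})\|du_0\|^2$, and then extend it
by this constant to $M'$. This gives the upper bound. If $u\in H^1(X_t)$ has
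the same means, the minimality of $u_0$ gives
\[
  \|du_0\|^2=\langle du_0,d\tilde u\rangle_Z
  \le\bigl(1+O(t^{-n/2})\bigr)\|du_0\|\,\|du\| ,
\]
which is the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Recall that $\Pi_1$ projects $\R^{N+1}$ onto the vectors of sum zero. On $X_t$
put
\[
  \Phi_1(du):=V_0^{1/2}\,\Pi_1a(u),\qquad
  \Phi_n\eta:=V_0^{-1/2}\,\Pi_1\Bigl(\int_{W_i}\eta\Bigr)_{0\le i\le N}.
\]
These maps do not depend on $G$. Since $\int\eta=0$ for $\eta\in\E^n$, we have
\[
  L(du,\eta)-\langle\Phi_1du,\Phi_n\eta\rangle=\int_{X_t}(u-u^\flat)\,\eta .
\]
So \eqref{eq:F2} gives \eqref{eq:A} for $j=1$. The form $\Phi_n^*\xi$ has
density $V_0^{-1/2}\xi_i$ on $W_i$ and vanishes on $W_*$, whence
$\Phi_n\Phi_n^*=I$. Furthermore,
\[
  \langle(\Phi_1\Phi_1^*)^{-1}\xi,\xi\rangle
  =\min\{\,\|du\|^2:\Phi_1du=\xi\,\}.
\]
So \eqref{eq:F3} and \eqref{eq:c} give \eqref{eq:B} for $j=1$.

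By Lemmas~\ref{lem:glue.forms} and~\ref{lem:glue.fun}, choosing first $\delta$
small and then $t$ large produces models with arbitrarily small error and with
volume arbitrarily close to $V$. Lemma~\ref{lem:main} completes the proof.
\end{proof}

%------------------------------------------------------------
\section{Applications}
\label{sec:appl}

\subsection{Multiplicities and large eigenvalues}
Taking all lists empty in Theorem~\ref{thm:main} answers Tanno's question in
the negative, in all degrees simultaneously.

\begin{cor}
On every closed oriented manifold of dimension $n\ge3$ there are metrics of
volume $1$ for which the smallest positive eigenvalue of the Laplacian on
forms of all degrees is arbitrarily large.
\end{cor}

Taking a single non-empty, constant list settles the question of
multiplicities in the middle degree.

\begin{cor}
On every closed oriented manifold of dimension $n\ge3$, the first eigenvalue
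on coexact forms of degree $\lfloor(n-1)/2\rfloor$ can have any multiplicity
if $n\not\equiv1\pmod4$, and any even multiplicity if $n\equiv1\pmod4$.
\end{cor}

\subsection{Conformal classes}
In the middle degree, the first eigenvalue is bounded below in a conformal
class once the volume is fixed \cite{J07}. Theorem~\ref{thm:main} therefore
cannot hold within a conformal class. If the volume is left free, however, a
bundle of thin parallel tubes can replace the anisotropic metric of
Section~\ref{sec:link}.

\begin{thm}
\label{thm:conf}
Let $(M,g_0)$ be a closed, connected, oriented Riemannian manifold of
dimension $n=2p+1\ge3$. Let $\Lambda$, the list for the degree $p$ and, if $p$
is odd, the signs be as in Theorem~\ref{thm:main}. Then there is a smooth
metric conformal to $g_0$ whose eigenvalues $\le\Lambda$ on coexact $p$-forms
are exactly those of the list, with the given multiplicities and signs.
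\end{thm}

\begin{proof}
Let $j=j'=p+1$. We use the data of Section~\ref{ssec:data} and the tubes
$U_a$, $a\in I_j$. For a metric $f^2g_0$, the squared norm of a $j$-form is
$\int|\omega|^2_{g_0}f^{-1}\,d\vol_{g_0}$.

Subdivide $D$ into $m^j$ equal cubes, and let $D_m$ be the union of the
concentric closed cubes of half the side length. Put
$U_{a,m}:=\Sph^{n-j}\times D_m\subset U_a$. Let $\mathcal F_m\subset\E^j$
consist of the forms vanishing outside $\bigcup_aU_{a,m}$. A closed $j$-form
supported in one tube is exact, so $\mathcal F_m$ is the orthogonal sum of its
parts in the individual tubes.

Let $d_{a,m}$ be the squared $g_0$-norm of the functional $\phi_a$ on
$\mathcal F_m$. It is bounded above independently of $m$. Testing with the
restriction of $\tau_a$ to $U_{a,m}$ shows that it is also bounded below by a
positive constant. Define
\[
  f:=w_a(G)/d_{a,m}\ \text{ on } U_{a,m},\qquad f:=s\ \text{ elsewhere}.
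\]
On $\mathcal F_m$ the resulting norm does not depend on $s$, and it is
equivalent to that of $g_0$ uniformly in $m$ and $G$. On this subspace
$\Psi_j\Psi_j^*=\sum_aw_av_av_a^T=G_j$.

We claim that the norm of $b_j$ on $\mathcal F_m$ tends to $0$ as
$m\to\infty$. By compactness and Lemma~\ref{lem:flux}, it suffices to show
that every weak limit $\omega$ of forms $\omega_m\in\mathcal F_m$ is a flux
form. Clearly $\omega$ vanishes outside the tubes. Fix a coordinate $y_i$ on
$D$. Near each component of $U_{a,m}$ let $\zeta_m$ be $y_i$ minus its value
at the centre of the corresponding small cube. Then $|\zeta_m|\le1/m$ on the
support of $\omega_m$, and so
\[
  dy_i\wedge\omega_m=d(\zeta_m\omega_m)\longrightarrow0
\]
in the sense of distributions. Thus $dy_i\wedge\omega=0$ for all $i$, which
means that $\omega$ is a multiple of $dy$ in each tube. This proves the claim.

Now fix a large $m$ and let $s\to0$. Lemma~\ref{lem:limit}, with $\mathcal
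F^j=\mathcal F_m$, shows that $f^2g_0$ and $\Phi_j:=\Psi_j$ satisfy
\eqref{eq:A} and \eqref{eq:B} with arbitrarily small error. The theorem
follows from Remark~\ref{rem:conf}.
\end{proof}

\begin{rem}
Our constructions give no control of the curvature. They also use the
orientation. On a non-orientable manifold the degrees $p$ and $n-1-p$ are no
longer tied to each other, and we have not shown that they can be prescribed
independently.
\end{rem}

%------------------------------------------------------------
\begin{thebibliography}{CdV88}

\bibitem[Ar]{Ar} V.~I. Arnold, \emph{The asymptotic Hopf invariant and its
applications}, Selecta Math. Soviet. \textbf{5} (1986), 327--345.

\bibitem[BT]{BT} R.~Bott and L.~W. Tu, \emph{Differential forms in algebraic
topology}, Springer, New York, 1982.

\bibitem[CC]{CC} B.~Colbois and G.~Courtois, \emph{Petites valeurs propres et
classe d'Euler des $S^1$-fibr\'es}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33}
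(2000), 611--645.

\bibitem[CD]{CD} B.~Colbois and J.~Dodziuk, \emph{Riemannian metrics with
large $\lambda_1$}, Proc. Amer. Math. Soc. \textbf{122} (1994), 905--906.

\bibitem[CdV86]{CdV86} Y.~Colin de Verdi\`ere, \emph{Sur la multiplicit\'e de
la premi\`ere valeur propre non nulle du laplacien}, Comment. Math. Helv.
\textbf{61} (1986), 254--270.

\bibitem[CdV87]{CdV87} Y.~Colin de Verdi\`ere, \emph{Construction de
laplaciens dont une partie finie du spectre est donn\'ee}, Ann. Sci. \'Ecole
Norm. Sup. \textbf{20} (1987), 599--615.

\bibitem[CdV88]{CdV88} Y.~Colin de Verdi\`ere, \emph{Sur une hypoth\`ese de
transversalit\'e d'Arnold}, Comment. Math. Helv. \textbf{63} (1988), 184--193.

\bibitem[Do]{Do} J.~Dodziuk, \emph{Eigenvalues of the Laplacian on forms},
Proc. Amer. Math. Soc. \textbf{85} (1982), 437--443.

\bibitem[EgP]{EgP} M.~Egidi and O.~Post, \emph{Asymptotic behaviour of the
Hodge Laplacian spectrum on graph-like manifolds}, J. Spectr. Theory
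\textbf{7} (2017), 433--469.

\bibitem[ExP]{ExP} P.~Exner and O.~Post, \emph{Convergence of spectra of
graph-like thin manifolds}, J. Geom. Phys. \textbf{54} (2005), 77--115;
arXiv:math-ph/0312028.

\bibitem[FH]{FH} M.~H. Freedman and Z.-X. He, \emph{Divergence-free fields:
energy and asymptotic crossing number}, Ann. of Math. \textbf{134} (1991),
189--229.

\bibitem[GP]{GP} G.~Gentile and V.~Pagliara, \emph{Riemannian metrics with
large first eigenvalue on forms of degree $p$}, Proc. Amer. Math. Soc.
\textbf{123} (1995), 3855--3858.

\bibitem[Gu]{Gu} P.~Guerini, \emph{Prescription du spectre du laplacien de
Hodge--de Rham}, Ann. Sci. \'Ecole Norm. Sup. \textbf{37} (2004), 270--303.

\bibitem[J07]{J07} P.~Jammes, \emph{Minoration conforme du spectre du
laplacien de Hodge--de Rham}, Manuscripta Math. \textbf{123} (2007), 15--23.

\bibitem[J08]{J08} P.~Jammes, \emph{Prescription du spectre du laplacien de
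Hodge--de Rham dans une classe conforme}, Comment. Math. Helv. \textbf{83}
(2008), 521--537.

\bibitem[J09]{J09} P.~Jammes, \emph{Construction de valeurs propres doubles du
laplacien de Hodge--de Rham}, J. Geom. Anal. \textbf{19} (2009), 643--654.

\bibitem[J11]{J11} P.~Jammes, \emph{Prescription de la multiplicit\'e des
valeurs propres du laplacien de Hodge--de Rham}, Comment. Math. Helv.
\textbf{86} (2011), 967--984.

\bibitem[J12]{J12} P.~Jammes, \emph{Sur la multiplicit\'e des valeurs propres
du laplacien de Witten}, Trans. Amer. Math. Soc. \text{364} (2012),
2825--2845.

\bibitem[Lo]{Lo} J.~Lohkamp, \emph{Discontinuity of geometric expansions},
Comment. Math. Helv. \textbf{71} (1996), 213--228.

\bibitem[Mo]{Mo} H.~K. Moffatt, \emph{The degree of knottedness of tangled
vortex lines}, J. Fluid Mech. \textbf{35} (1969), 117--129.

\bibitem[St]{St} N.~Steenrod, \emph{The topology of fibre bundles}, Princeton
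University Press, 1951.

\bibitem[Ta]{Ta} S.~Tanno, \emph{Geometric expressions of eigen $1$-forms of
the Laplacian on spheres}, in: Spectra of Riemannian manifolds, Kaigai, Tokyo,
1983, 115--128.

\bibitem[Te]{Te} R.~Temam, \emph{Navier--Stokes equations. Theory and
numerical analysis}, North-Holland, Amsterdam, 1977.

\end{thebibliography}

\end{document}
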